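\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assu}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fr}{\mathfrak{r}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rad}{rad}

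\begin{document}
\title{On the product of the Tamagawa numbers of a modular abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the product of the Tamagawa numbers of a semistable modular abelian variety over $\Q$ is at most a fixed power of its conductor, with an exponent independent of the dimension.
A bound of this kind was obtained by Pasten for elliptic curves.
Our main tool is a lower bound for integral modular forms on Shimura curves which is uniform in the weight and, in that generality, sharp up to logarithms.
It also lowers the known exponents in dimension one. As an application, the number of divisors of $abc$ is $O_\varepsilon(\rad(abc)^{3/2+\varepsilon})$ for coprime positive integers with $a+b=c$.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Overview}
\subsubsection{Main result}
For an abelian variety $B$ over $\Q$, let $N_B$ be its conductor and $\Phi_p(B)$ the group of geometric components of its N\'eron model at $p$.
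The Tamagawa number of $B$ at $p$ divides $\#\Phi_p(B)$.
Conjectures of Szpiro type predict that the product of these numbers is polynomially bounded in $N_B$, at least when the dimension is fixed (cf.~\cite{Hin}).
We establish this for semistable modular abelian varieties, uniformly in the dimension.

Here $B$ is called \textbf{modular} if it is a quotient of some $J_1(M)$.
By \cite{Rib92, KW}, this amounts to $B$ being isogenous to a product of abelian varieties of $\mathrm{GL}_2$-type.

\begin{thm}[Main Theorem] \label{thm:main}
\begin{enumerate}
\item There is an absolute constant $C$ such that every semistable modular abelian variety $B$ over $\Q$ satisfies
\[ \prod_p \#\Phi_p(B) \le N_B^{\,C}. \]
\item Let $E/\Q$ be a semistable elliptic curve with conductor $N$, minimal discriminant $\Delta$, and $n$ bad primes. Then
\begin{equation} \label{eqn:elliptic}
\prod_{p \mid N} v_p(\Delta) \ll_\varepsilon
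\begin{cases}
N^{3/2+\varepsilon} & \text{if $n$ is even,}\\
N^{3/2+6/(n-1)+\varepsilon} & \text{if $n\ge 3$ is odd.}
\end{cases}
\end{equation}
In all cases the product is $O_\varepsilon(N^{3+\varepsilon})$.
\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}
\item Pasten proved the bound $O_\varepsilon(N^{11/2+\varepsilon})$ for semistable elliptic curves \cite[Theorem 1.12]{Pas24}.
His proof uses Mazur's isogeny theorem and results on Fermat-type equations, which have no counterpart in higher dimension.
We know of no earlier polynomial bound for the semistable simple varieties of $\mathrm{GL}_2$-type of any given dimension greater than one.
\item Apart from the value of $C$, part (1) cannot be improved. For $B=X_0(11)^m$ the product is $5^m$ and the conductor is $11^m$.
\item For elliptic curves the expected exponent is $\varepsilon$ \cite[Conjecture 1.14]{Pas24}. We do not prove that conjecture.
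\end{enumerate}
\end{rem}

\subsubsection{Our approach}
We keep Pasten's strategy of comparing a modular curve with a Shimura curve. It has two steps.

The first step bounds the Tamagawa numbers by the ratio of the congruence ideals of a newform on the two curves.
We carry out the argument of Ribet and Takahashi \cite{RT, Tak} over the ring of integers of the Hecke field, and we bound the error at every prime, including $2$ and the Eisenstein primes.
We refer to this step as the \emph{monodromy estimate}.

The ratio of congruence ideals is also a ratio of Petersson norms, so it remains to show that an integral quaternionic form is not too small.
Pasten does this by evaluating the form at a CM point.
We use the zeros of the form instead.
A small form must have zeros of small height.
Hecke correspondences show that points of small height are scarce, so these zeros must have high multiplicity.
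By Jensen's formula, zeros of high multiplicity increase the norm, and they do so by exactly the amount needed.
The argument works in every weight, which lets us treat all Galois conjugates of a newform at once by taking their product.
We refer to this step as the \emph{norm estimate}.

\subsubsection{Applications}
In \S\ref{sec:applications} we prove that coprime positive integers with $a+b=c$ satisfy
\[ \prod_{p \mid abc} (v_p(abc)+1) \ll_\varepsilon \rad(abc)^{3/2+\varepsilon}. \]
The previous exponent was $8/3$ \cite[Theorem 1.11]{Pas24}.
We also find the asymptotic size of the essential minimum of the Faltings height on a Shimura curve.

\subsubsection{Related results}
Exact formulas of Ribet--Takahashi type for newforms with arbitrary Hecke field, at one prime of that field and under hypotheses on the residual representation, appear in \cite{Kha, PW, BKM}.
For our purpose no prime may be excluded, but an inequality is enough.
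Bounds for heights, such as those of \cite{MP, vK, Pas26}, control the bad primes one at a time. They do not give a polynomial bound for the product when there are many bad primes.

\subsection{Organization}
Section \ref{sec:ideals} introduces the ideals that we compare and states the two estimates.
The monodromy estimate is proved in \S\ref{sec:monodromy}.
The lower bound for integral forms occupies \S\ref{sec:forms}, and the norm estimate is deduced from it in \S\ref{sec:norms}.
Theorem \ref{thm:main} is proved in \S\ref{sec:proof}, and \S\ref{sec:applications} contains the applications.

The letter $C$ denotes an absolute constant which may change from line to line, and $C_\varepsilon$ depends only on $\varepsilon$. The same convention applies to $\ll$ and $\ll_\varepsilon$.

\section{Congruence ideals and Tamagawa ideals} \label{sec:ideals}
\subsection{The setting}
Let $f=\sum a_mq^m \in S_2(\Gamma_0(N))$ be a newform.
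Its Hecke field $K$ is totally real. Write $d=[K:\Q]$, let $\cO$ be the ring of integers of $K$, and let $\Nm$ be the absolute norm.
Let $A_f$ be the optimal quotient of $J_0(N)$ attached to $f$.
We fix an abelian variety $A/\Q$ which is isogenous to $A_f$ and on which all of $\cO$ acts.

\begin{assu} \label{assu}
We are in one of the following two cases.
\begin{enumerate}
\item[(SS)] $N$ is square-free, and $\cP$ is the set of primes dividing $N$.
\item[(FH)] $A$ is the Frey--Hellegouarch curve $y^2=x(x-a)(x+b)$ of coprime positive integers $a+b=c$, and $\cP$ is the set of odd primes dividing $abc$.
\end{enumerate}
\end{assu}

Put $n=\#\cP$. In case (FH), the quotient $N/\prod_{p\in\cP}p$ divides $2^8$, and $v_p(\Delta)=2v_p(abc)$ for $p\in\cP$.

An integer $D$ is \textbf{admissible} if it is the product of an even number of distinct primes in $\cP$.
For such $D$ we put $M=N/D$ and write $J^D$ for the Jacobian of the Shimura curve $X_0^D(M)$. Thus $J^1=J_0(N)$.
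By the Jacquet--Langlands correspondence and the isogeny theorem, $\Hom(J^D,A)$ is an invertible $\cO$-module.

\subsection{Four ideals}
Let $x_i,y_i$ be a symplectic basis of $H_1(J^D,\Z)$. For $\alpha\in\Hom(J^D,A)$ put
\[ \delta(\alpha)=\sum_i \alpha(x_i)\wedge\alpha(y_i)\in \wedge^2_{\cO}H_1(A,\Z). \]
This is independent of the basis, and $\delta(t\alpha)=t^2\delta(\alpha)$ for $t\in\cO$.
Let $\Lie(A)$ be the Lie algebra of the N\'eron model over $\Z$.
Let $\partial\in\Lie(J^1)\otimes\Q$ be the linear form $a_1$ on cusp forms.

\begin{defn}
\begin{enumerate}
\item The \textbf{congruence ideal} $\delta_D$ is the ideal such that the elements $\delta(\alpha)$ span $\delta_D\cdot\wedge^2_{\cO}H_1(A,\Z)$.
\item For $p\in\cP$, the \textbf{Tamagawa ideal} $\fc_p$ is the Fitting ideal of the $\cO$-module $\Phi_p(A)$. Thus $\Nm\fc_p=\#\Phi_p(A)$.
\item The \textbf{reducibility ideal} $\fr$ is defined by the rule that a prime power $\lambda^i$ divides $\fr$ if and only if $A[\lambda^i]$ has a Galois-stable submodule isomorphic to $\cO/\lambda^i$.
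\item The \textbf{Manin ideal} $\fm$ is the fractional ideal such that the vectors $d\alpha(\partial)$, for $\alpha\in\Hom(J^1,A)$, span $\fm\cdot\Lie(A)$.
\end{enumerate}
\end{defn}
When $d=1$ we identify ideals with their positive generators, so that $\fc_p=v_p(\Delta)$.

\subsection{The idea of proof}
The proof follows the chain
\[ \prod_{p\mid D}\fc_p \ \overset{\S\ref{sec:monodromy}}{\longleftrightarrow}\ \delta_1/\delta_D \ \overset{\S\ref{sec:norms}}{\longleftrightarrow}\ \text{Petersson norms} \ \overset{\S\ref{sec:forms}}{\longleftrightarrow}\ \text{heights of zeros}. \]

\begin{prop}[Monodromy estimate] \label{prop:monodromy}
Let $D>1$ be admissible.
\begin{enumerate}
\item In case {\rm (SS)}, we have $\prod_{p\mid D}\Nm\fc_p\le N^{Cd}\,\Nm(\delta_1/\delta_D)$.
\item Suppose that $d=1$. If every prime in $\cP$ divides $D$, then $\prod_{p\mid D}\fc_p\le C^n\,\delta_1/\delta_D$.
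If all but one divide $D$, then $\prod_{p\mid D}\fc_p\le C^nD^{4/(n-1)}\,\delta_1/\delta_D$.
\end{enumerate}
\end{prop}

\begin{thm}[Norm estimate] \label{thm:norm}
For every admissible $D>1$,
\[ \Nm(\delta_1/\delta_D)\le (\Nm\fm)^2\,\bigl(C_\varepsilon N^\varepsilon D^{3/2}M^2\bigr)^d . \]
\end{thm}

\section{Congruence ideals and monodromy} \label{sec:monodromy}
This section proves Proposition \ref{prop:monodromy}.

\subsection{Preliminaries on uniformization}
We use the following facts from \cite[Expos\'e IX]{SGA7} and \cite[Chapter III]{FC}.
An abelian variety $B$ with semistable reduction at $p$ is, over $\Q_p$, the analytic quotient of a semi-abelian variety $G$ by a lattice $Y_p(B)$.
Let $\Xi_p(B)$ be the cocharacter group of the torus of $G$.
The valuation gives an injection $v:Y_p(B)\to\Xi_p(B)$ with cokernel $\Phi_p(B)$.
For every prime $\ell$, including $p$, there is a filtration by saturated submodules
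\[ \Xi_p(B)\otimes\Z_\ell(1)\subseteq T_\ell G\subseteq T_\ell B, \qquad T_\ell B/T_\ell G=Y_p(B)\otimes\Z_\ell . \]
All of this is covariant in $B$.

For a Jacobian, the two submodules are orthogonal complements under the Weil pairing.
The polarization identifies $Y_p$ with the dual of $\Xi_p$, compatibly with the Weil pairing, and $u(y,y')=\langle y,vy'\rangle$ is the monodromy pairing.
The variety $A$ has toric reduction at each $p\in\cP$, so $vY_p(A)=\fc_p\Xi_p(A)$.

We need three standard properties of $J^D$. See \cite{Rib90}, \cite[Proposition 1]{RT}, \cite{Buz} and \cite{BC}.
\begin{enumerate}
\item[(J1)] If $D$ and $Dpr$ are admissible, then $Y_r(J^{Dpr})$ embeds in $Y_p(J^D)$ with torsion-free cokernel. The embedding respects $u$ and the Hecke operators $T_\ell$ for $\ell\nmid N$.
\item[(J2)] If $p\in\cP$ does not divide $D$, then $Y_p(J^D)$ is the group of divisors of degree zero on the set of supersingular points.
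The pairing $u$ extends to a diagonal pairing on all divisors, with entries dividing $12$. For $\ell\nmid N$, the operator $T_\ell$ on divisors is self-adjoint and multiplies degrees by $\ell+1$.
\item[(J3)] If $r\mid D$, then $J^D$ has split toric reduction over the unramified quadratic extension $\Q_{r^2}$ of $\Q_r$.
\end{enumerate}

\subsection{The comparison formula}
Let $p\in\cP$.
Define an ideal $\fj_p(D)$ by requiring that the images of $\Xi_p(J^D)$ under all $\alpha\in\Hom(J^D,A)$ span $\fj_p(D)\,\Xi_p(A)$.
Let $Y^f\subseteq Y_p(J^D)\otimes\cO$ be the $f$-eigenmodule. It is saturated of rank one, and we put $\fh_p(D)=u(Y^f,Y^f)$.
For optimal elliptic quotients, the next lemma is a formula of Takahashi \cite{Tak}.

\begin{lem} \label{lem:takahashi}
We have $\delta_D\,\fc_p=\fj_p(D)^2\,\fh_p(D)$.
\end{lem}
\begin{proof}
We work at a prime $\lambda\mid\ell$ of $\cO$ and choose $\alpha$ generating $\Hom(J^D,A)$ at $\lambda$.
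View the induced map $\alpha_\Xi:\Xi_p(J^D)\to\Xi_p(A)$ as an element of $Y_p(J^D)\otimes\Xi_p(A)$.
It is an $f$-eigenvector, and so it generates $\fj_p(D)\,Y^f\otimes_\cO\Xi_p(A)$ at $\lambda$.
Hence $u(\alpha_\Xi,\alpha_\Xi)$ generates $\fj_p(D)^2\fh_p(D)\,\Xi_p(A)^{\otimes2}$.

Now compute $\delta(\alpha)$ in a symplectic basis of $T_\ell J^D$ adapted to the filtration.
The middle graded piece contributes nothing, since $\alpha$ maps $T_\ell G$ into the rank one module $\Xi_p(A)\otimes\Z_\ell(1)$.
Let $\xi_i$ and $\eta_i$ be dual bases of $\Xi_p(J^D)$ and $Y_p(J^D)$.
Up to a unit, $\delta(\alpha)$ is then $\sum\alpha(\xi_i)\otimes\alpha(\eta_i)\in\Xi_p(A)\otimes_\cO Y_p(A)$.
The map $1\otimes v$ takes this element to $u(\alpha_\Xi,\alpha_\Xi)$ and has image $\fc_p\Xi_p(A)^{\otimes2}$.
\end{proof}

By (J1) we have $\fh_r(Dpr)=\fh_p(D)$. Therefore
\begin{equation} \label{eqn:RT}
\frac{\delta_D}{\delta_{Dpr}}=\fc_p\,\fc_r\cdot\Bigl(\frac{\fj_p(D)}{\fc_p}\Bigr)^2\cdot\fj_r(Dpr)^{-2}.
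\end{equation}
The next lemma bounds the last two factors. Part (2) is the Eisenstein property of component groups \cite{Rib90}, and part (3) is a variant of an observation in \cite{PR}.

\begin{lem} \label{lem:j}
\begin{enumerate}
\item For all $p\in\cP$, the ideal $\fj_p(D)$ divides $\fr\,\fc_p$.
\item If $p\nmid D$, then $\fc_p$ divides $12(\ell+1-a_\ell)\,\fj_p(D)$ for every prime $\ell\nmid N$.
\item If $r\mid D$, then $\fj_r(D)$ divides $2(r^2-1)\,\fr$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\lambda\mid\ell$ and $\alpha$ be as in the previous proof, and let $T'$ be the $\cO_\lambda$-span of the image of $T_\ell J^D$ in $T_\lambda A$.
If $T'$ were contained in $\lambda T_\lambda A$, then $\alpha$ would lie in $\lambda\Hom(J^D,A)$.
So $T_\lambda A/T'\simeq\cO/\lambda^i$ for some $i$, and $T'/\lambda^iT_\lambda A$ is a Galois-stable submodule isomorphic to $\cO/\lambda^i$.
Thus $T'\supseteq\fr\,T_\lambda A$. Projecting to $Y_p(A)$ and applying $v$ gives (1).

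For (3), let $g\in\mathrm{Gal}(\overline{\Q}_r/\Q_{r^2})$ and let $\chi$ be the $\ell$-adic cyclotomic character.
Write $\Xi=\Xi_r(A)\otimes_\cO\cO_\lambda(1)$.
By (J3) we have $(g-1)T'\subseteq\fj_r(D)\,\Xi$.
Since $T'$ contains $\fr\,\Xi$, on which $g$ acts by $\chi(g)$, the ideal $\fj_r(D)$ divides $(\chi(g)-1)\fr$ at $\lambda$.
We can arrange $\chi(g)=r^2$ if $\ell\ne r$, and $\chi(g)=-1$ if $\ell=r$.

For (2), let $\xi\in\Xi_p(J^D)$. By (J2) we can write $12\xi=u(y,\cdot)$ for a divisor $y$, and $(T_\ell-\ell-1)y$ has degree zero.
So $12(T_\ell-\ell-1)\xi$ lies in $vY_p(J^D)$. Now apply any $\alpha\in\Hom(J^D,A)$.
\end{proof}

\subsection{The semistable case}
Assume (SS). Let $\ell_1<\ell_2$ be the two smallest primes not dividing $N$, and put
\[ \gamma=(\ell_1+1-a_{\ell_1})(\ell_2+1-a_{\ell_2}). \]
We have $\ell_2\le(n+2)^2$, so the Weil bound gives $0<|\sigma(\gamma)|\le(n+3)^4$ for every real embedding $\sigma$ of $K$.
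As $N\ge(n+1)!$, it follows that
\begin{equation} \label{eqn:gamma}
(\Nm\gamma)^n\le N^{Cd}.
\end{equation}

\begin{lem} \label{lem:reducible}
In case {\rm (SS)}, the ideal $\fr$ divides $\gamma^2$.
\end{lem}
\begin{proof}
Suppose that $\lambda^i\mid\fr$ with $\lambda\mid\ell$ and $i\ge1$.
The trace on $A[\lambda^i]$ is then a sum of two characters $\chi_1+\chi_2$.
Inertia at a prime $p\neq\ell$ acts with $(g-1)^2=0$.
So modulo $\lambda^{\lceil i/2\rceil}$ both characters are unramified outside $\ell$, and they factor through $\mathrm{Gal}(\Q(\mu_{\ell^\infty})/\Q)$.
The inertia group $I_\ell$ surjects onto this group.

If $\ell\nmid N$ and $a_\ell\in\lambda$, then $A[\lambda]$ is irreducible by Fontaine's theorem \cite[Theorem 2.6]{Edi}.
Hence $T_\lambda A$ is either ordinary or multiplicative at $\ell$, and its trace on $I_\ell$ is $1+\chi$.
It follows that $\chi_1+\chi_2\equiv1+\chi \pmod{\lambda^{\lceil i/2\rceil}}$ on the whole Galois group.
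One of $\ell_1,\ell_2$ differs from $\ell$, and evaluating at its Frobenius shows that $\lambda^{\lceil i/2\rceil}$ divides $\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:monodromy}(1)]
By \eqref{eqn:RT} and Lemmas \ref{lem:j} and \ref{lem:reducible},
\[ \Nm(\fc_p\fc_r)\le\Nm(\delta_{D'}/\delta_{D'pr})\cdot\Nm\bigl(24(r^2-1)\gamma^3\bigr)^2 \]
whenever $D'$ and $D'pr$ are admissible. Pass from $1$ to $D$ two primes at a time, multiply these inequalities, and use \eqref{eqn:gamma}.
\end{proof}

\subsection{Elliptic curves}
Assume $d=1$. The argument of this subsection is Pasten's (cf.~\cite[Theorems 1.4 and 1.5]{Pas24}).

\begin{lem} \label{lem:gcd}
If $\cP\neq\emptyset$, the greatest common divisor of the $\fc_p$, for $p\in\cP$, is bounded by an absolute constant.
\end{lem}
\begin{proof}
In case (SS) it is at most $5$ by \cite[Th\'eor\`eme 1]{MO}.
In case (FH) it equals $2m$, where $m$ is the greatest common divisor of the $v_p(abc)$ for $p\in\cP$.
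Each divisor $k$ of $m$ turns $a+b=c$ into a solution of $\pm x^k\pm2^iy^k\pm z^k=0$ in coprime nonzero integers, with $0\le i<k$ and $|xyz|>1$.
There is no such solution when $k\ge11$ is prime \cite{Wil, Rib97, DM}.
There are finitely many when $k\in\{4,5,7,9\}$, by \cite{Fal}.
So $m$ divides $6$ for all but finitely many triples.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:monodromy}(2)]
Write $x\approx y$ if $x/y$ lies in a finite set of positive rationals independent of all data.
We have $\fr\le163$ by \cite{Maz, Ken}.
The greatest common divisor of the numbers $\ell+1-a_\ell$, for $\ell\nmid N$, divides the order of the rational torsion subgroup of a curve isogenous to $A$ \cite[Theorem 2]{Kat}. It is therefore at most $16$ \cite{Maz}.
By Lemma \ref{lem:j}, we get $\fj_p(D')\approx\fc_p$ for admissible $D'$ and $p\nmid D'$. So \eqref{eqn:RT} reads
\begin{equation} \label{eqn:RT2}
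\delta_{D'}/\delta_{D'pr}\approx\fc_p\fc_r\,\fj_r(D'pr)^{-2}.
\end{equation}
Exchanging $p$ and $r$ shows that, up to $\approx$, the number $\fj_r(D')$ is the same for all $r\mid D'$. Call it $\fj(D')$.

We claim that $\fj(D')$ is bounded unless exactly one prime of $\cP$ fails to divide $D'$.
By Lemma \ref{lem:gcd}, it suffices to show that $\fj(D')$ divides a bounded multiple of $\fc_s$ for each $s\in\cP$.
For $s\mid D'$ this is Lemma \ref{lem:j}(1).
Otherwise choose $t\in\cP$ not dividing $D's$, and write $D'=D_0pr$.
Apply \eqref{eqn:RT2} along the two chains $D_0,D',D'st$ and $D_0,D_0st,D'st$.
This gives $\fj(D')\approx\fj_s(D_0st)$, and Lemma \ref{lem:j}(1) applies again.

Now multiply \eqref{eqn:RT2} along a chain from $1$ to $D$ in which the smallest prime $r$ of $D$ enters last.
If every prime in $\cP$ divides $D$, all the factors $\fj$ are bounded.
If one prime is left over, this holds for all but the last factor, and $\fj_r(D)\ll r^2\le D^{2/(n-1)}$ by Lemma \ref{lem:j}(3).
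\end{proof}

\section{Integral forms on Shimura curves} \label{sec:forms}
This section is independent of the previous ones. Its purpose is Theorem \ref{thm:forms} below.

\subsection{Preliminaries on heights}
Let $\cO_D$ be a maximal order in the indefinite quaternion algebra over $\Q$ of discriminant $D>1$.
Let $\cX$ be the moduli stack over $\Z$ of abelian surfaces with a special action of $\cO_D$.
It is proper, regular and semistable \cite{BC}.
Let $X$ be the coarse curve of $\cX_\Q$, so that $X(\C)=\cO_D^1\backslash\cH$.
Each $P\in X(\C)$ has a ramification index $e_P\le3$ under $\cH\to X(\C)$.

Let $\cL$ be the relative dualizing sheaf of $\cX$, with the metric $|d\tau|=2\,\mathrm{Im}\,\tau$. In a unit disc coordinate on $\cH$ this is $|dz|=1-|z|^2$.
A power of $\cL$ descends to the coarse scheme of $\cX$, and we take intersection numbers there.
The degree of $\cL$ on $X$ is $V=\varphi(D)/6$. Its curvature is $V\mu$, where $\mu$ is the hyperbolic probability measure.

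Let $h:X(\overline{\Q})\to\mathbb{R}$ be the height attached to $\cL$, and let $h_X=\cL^2/(2V)$ be the normalized arithmetic self-intersection.
By \cite[Theorem 1.1]{Yuan1}, the square of $\cL$ is isomorphic to the square of the Hodge bundle. In particular $\cL$ is relatively ample. The same theorem gives
\begin{equation} \label{eqn:KS}
h(P)=h_{\mathrm{Fal}}(P)+\tfrac12\log D,
\end{equation}
where $h_{\mathrm{Fal}}(P)$ is the stable Faltings height of the surface attached to $P$, normalized as in \cite{Yuan1}.
The formula of Kudla--Rapoport--Yang \cite[Theorem 1.0.5]{KRY}, in the form \cite[Theorem 1.1]{Yuan2}, is
\begin{equation} \label{eqn:KRY}
h_X=-\frac{\zeta'(-1)}{\zeta(-1)}-\frac12+\sum_{p\mid D}\frac{3p-1}{4(p-1)}\log p .
\end{equation}
Hence $\frac34\log D-3<h_X\le\frac34\log D+\frac12\log\log D+C$.

Finally, the arithmetic Hilbert--Samuel theorem \cite[Theorem 1.4]{Zha} and Minkowski's theorem provide an integer $k_0\geq 1$ and a nonzero $s_0\in H^0(\cX,\cL^{k_0})$ such that
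\begin{equation} \label{eqn:small}
\sup|s_0|\le\exp\bigl(-k_0(h_X-\tfrac14)\bigr).
\end{equation}

\begin{thm} \label{thm:forms}
For every $k\ge1$ and every nonzero $s\in H^0(\cX,\cL^k)$,
\[ \int_{X(\C)}|s|^{2/k}\,d\mu\ \gg\ e^{-2h_X}(\log D)^{-8}\ \gg\ D^{-3/2}(\log D)^{-9}. \]
\end{thm}
The section $s_0$ shows that the exponent $3/2$ is optimal for a bound valid in all weights.

\subsection{Points of small height}
For $P\in X(\overline{\Q})$ put $t_P=h_X-1-h(P)$.

\begin{lem} \label{lem:small_points}
We have $\sum_{t_P\ge1}e^{t_P}\ll V(\log D)^3$.
\end{lem}
\begin{proof}
Let $\nu(x)$ be the number of points with $t_P\ge x$. Put $H=h_X+4$, so that $1<H\ll\log D$.

\emph{Step 1: we have $t_P<H$ for all $P$, and $\nu(1)\le3VH$.}
Let $o_P$ be the order of vanishing of $s_0$ at a point of $\cH$ above $P$. Then $\sum_Po_P\le3k_0V$.
Extend $P$ to a point of $\cX$ over the integers of a number field.
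The leading Taylor coefficient of $s_0$ at $P$ is a nonzero rational section of $P^*\cL^{k_0+o_P}$.

This section is integral at every finite place. That is clear where $P$ reduces to a smooth point.
At a node, the completed local ring is $W[[x,y]]/(xy-p)$ and $\cL$ is generated by $dx/x$.
The substitution $x=x(P)(1+z)$, $y=y(P)(1+z)^{-1}$ turns $s_0$ into $(dz)^{k_0}$ times a power series in $z$ with integral coefficients, and $dz$ generates $P^*\cL$.

At an infinite place, Cauchy's inequality on the circle $|z|=1/2$ bounds the norm of the leading coefficient by $2^{k_0+o_P}\sup|s_0|$.
So \eqref{eqn:small} gives
\[ (k_0+o_P)(h(P)+\log2)\ge k_0(h_X-\tfrac14). \]
Since $H-t_P=h(P)+5$, this implies $(1+o_P/k_0)(H-t_P)\ge H$.
Thus $t_P<H$, and $t_P\ge1$ forces $o_P\ge k_0/H$. Step 1 follows.

\emph{Step 2: for a prime $\ell\nmid D$, we have $\nu(x-\log\ell)\ge\frac{\ell-1}{3}\nu(x)$.}
Let $\Gamma$ be the group of units of positive norm in $\cO_D[1/\ell]$, modulo its centre.
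By strong approximation it acts transitively on the vertices of the tree $\mathcal{T}$ of $\mathrm{PGL}_2(\Q_\ell)$, and a vertex has stabilizer $\cO_D^1/\{\pm1\}$.
So the $\ell$-power Hecke orbit of the image of $\tau\in\cH$ is the set of vertices of $\Gamma_\tau\backslash\mathcal{T}$, where $\Gamma_\tau$ is the stabilizer of $\tau$.

The group $\Gamma_\tau$ is trivial or comes from an imaginary quadratic field. Hence it preserves a subtree $\mathcal{T}_0$ which is a vertex, an edge or a line.
Fix $\tau$ and $\mathcal{T}_0$ once for each Hecke orbit.
Call a neighbour of a vertex its \emph{child} if it is farther from $\mathcal{T}_0$.
Each vertex has at least $\ell-1$ children and is the child of at most one vertex.
This relation is $\Gamma_\tau$-invariant, and vertex stabilizers in $\Gamma_\tau$ have order at most $3$.
So each point of $X$ has at least $(\ell-1)/3$ children, and distinct points have disjoint sets of children.

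A point and its child are related by an isogeny of degree $\ell^2$.
By \eqref{eqn:KS} and \cite[Lemma 5]{Fal}, the height of the child is larger by at most $\log\ell$. Step 2 follows.

\emph{Step 3.}
If $e^x\ge C\log D$ with $C$ large, Chebyshev's estimates give a prime $\ell\nmid D$ between $e^{x-1}/2$ and $e^{x-1}$.
Steps 1 and 2 then give $\nu(x)\ll VHe^{-x}$.
For smaller $x\geq1$ we use $\nu(x)\le\nu(1)$.
In both ranges $\nu(x)\ll V(\log D)^2e^{-x}$.
The sum in the lemma is at most the sum of $e^{x+1}\nu(x)$ over the integers $1\le x\le H$.
\end{proof}

\subsection{Zeros of high multiplicity}
For a nonzero holomorphic section $s$ of $\cL^k$, write $\frac1k\mathrm{div}(s)=\sum_Pw_P[P]$ on $X(\C)$.
Then $\sum_Pw_P=V$, and $s$ vanishes to order $ke_Pw_P$ at each point of $\cH$ above $P$.
Put
\[ \phi=\frac1k\log|s|,\qquad S=\frac1V\sum_Pw_P\log^+w_P . \]
The following lemma sharpens the inequality between the geometric and the arithmetic mean.

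\begin{lem} \label{lem:jensen}
We have $\int\phi\,d\mu\le\frac12\log\int e^{2\phi}d\mu-S+\log\log D+C$.
\end{lem}
\begin{proof}
Scale $s$ so that $\int e^{2\phi}d\mu=1$, and write $\phi=\phi^+-\phi^-$. Then $\int\phi^+d\mu\le\frac12$.
Put $y_0=1/(3V+3)$, $\Lambda=-\log y_0>1$ and $\rho=\sqrt{1-y_0}$.
For $\tau\in\cH$, let $z_\tau$ be a unit disc coordinate centred at $\tau$, and let $\mathsf{M}\phi(\tau)$ be the mean of $\phi$ on the circle $|z_\tau|=\rho$.

For $\zeta\in\cH$ above $P$, put $b_\zeta=e_Pw_P\le3V$ and $g(\tau,\zeta)=\log^+(\rho/|z_\tau(\zeta)|)$.
Jensen's formula reads
\[ \mathsf{M}\phi(\tau)=\phi(\tau)+\sum_\zeta b_\zeta\,g(\tau,\zeta)-\Lambda . \]
The function $x\mapsto(x-\Lambda)^+$ is superadditive for $x\ge0$, so
\begin{equation} \label{eqn:jensen}
\phi^-(\tau)+\mathsf{M}(\phi^+)(\tau)\ge\sum_\zeta\bigl(b_\zeta\,g(\tau,\zeta)-\Lambda\bigr)^+ .
\end{equation}

We integrate \eqref{eqn:jensen} over $X(\C)$ against $V\mu$.
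The operator $\mathsf{M}$ preserves integrals, so the left side gives at most $V\int\phi^-d\mu+V/2$.
On the right, the terms above $P$ unfold to $1/e_P$ times an integral over $\cH$.
In the variable $y=1-|z_\tau(\zeta)|^2$, the measure $V\mu$ becomes $2y^{-2}dy$, and $g\ge(y-y_0)/2$ for $y\ge y_0$.
Write $b=e_Pw_P$, and note that $by_0\le1$. If $b>3\Lambda$, the integral over $\cH$ is at least
\[ \int_{3\Lambda/b}^1\bigl(b(y-y_0)-2\Lambda\bigr)\frac{dy}{y^2}\ \ge\ b\bigl(\log^+b-\log(3\Lambda)-1\bigr). \]
If $b\le3\Lambda$, the last expression is not positive, so it is still a lower bound.

Dividing by $e_P$ and summing over $P$, we obtain $\int\phi^-d\mu\ge S-\log(3\Lambda)-\frac32$.
The lemma follows because $\Lambda\ll\log D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forms}]
Replacing $s$ by a power, we may assume that it descends to the coarse scheme.
We compute $\cL^2$ with the section $s$. Vertical components of its divisor contribute nonnegatively, so
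\[ 2Vh_X\ge\sum_Pw_Ph(P)-V\int\phi\,d\mu . \]
In terms of $t_P$, this says that
\[ \int\phi\,d\mu\ge-h_X-1-\frac1V\sum_Pw_Pt_P . \]
For $w,L>0$ and real $t$, we have $wt\le w\log(wL)+e^t/L$.
Apply this with $L=(\log D)^3$ to the terms with $t_P\ge1$. The other terms sum to at most $V$.
By Lemma \ref{lem:small_points},
\[ \int\phi\,d\mu\ge-h_X-S-3\log\log D-C . \]
On comparing with Lemma \ref{lem:jensen}, the term $S$ cancels and we get
\[ \frac12\log\int|s|^{2/k}d\mu\ge-h_X-4\log\log D-C . \qedhere \]
\end{proof}

\section{Congruence ideals and Petersson norms} \label{sec:norms}
We now deduce Theorem \ref{thm:norm} from Theorem \ref{thm:forms}.

\subsection{Local computation}
Let $D>1$ be admissible. The curve $X_0^D(M)$ is the coarse space of a finite \'etale cover of $\cX_\Q$ of degree $\psi=M\prod_{p\mid M}(1+1/p)$.
A differential on $X_0^D(M)$ is thus a section of the pullback of $\cL$. We measure its $p$-adic size with the integral structure of $\cL$.

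Put $\rho_p=1$ if $p\nmid M$, and $\rho_p=p^{-v_p(M)-1/(p-1)}$ if $p\mid M$. Put $\kappa_2=2$, and $\kappa_p=1$ for odd $p$.

\begin{lem} \label{lem:denominators}
Let $\omega$ be an invariant differential on the N\'eron model of $A$, and let $\alpha\in\Hom(J^D,A)$.
Suppose that $P\in\cX(\overline{\Z}_p)$ reduces to a smooth point, which is ordinary if $p\mid M$.
Then $|\alpha^*\omega(P')|_p\le\kappa_p/\rho_p$ at each point $P'$ of the cover above $P$.
\end{lem}
\begin{proof}
We work over a large finite extension of $\Q_p$, over which $A$ is semistable.
There $\kappa_p\omega$ is integral on the N\'eron model.
This needs proof only for $p=2$ in case (FH), where it follows from $v_2(c_4)\le4$ for the minimal model over $\Z$.

The deformation space of the reduction of $P$ is an open unit disc. Choose a coordinate $z$ centred at $P$. Then $dz$ generates $\cL$.
The level structure of $P'$ extends over the disc $|z|<\rho_p$.
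This is clear for its prime-to-$p$ part.
If $p\mid M$, the $p$-divisible group is the square of an ordinary group of height two, and we take $1+z$ to be its Serre--Tate parameter divided by the value at $P$.
The $p^{v_p(M)}$-torsion is constant wherever $1+z$ has an analytic $p^{v_p(M)}$-th root, and this holds for $|z|<\rho_p$.

We obtain an analytic map from this disc to $X_0^D(M)$. Compose it with the Albanese map based at $P'$ and with $\alpha$.
On a closed subdisc of radius $\rho<\rho_p$, with $\rho\in p^{\Q}$, the composite extends after a finite base change to a map from the formal affine line to the N\'eron model \cite{BS}.
Its reduction maps $\mathbb{A}^1$ to a semi-abelian variety and is therefore constant.
So the subdisc maps into the formal group, and $\kappa_p\omega$ pulls back to $F(z)\,dz$ with $|F(0)|_p\le1/\rho$. Let $\rho$ tend to $\rho_p$.
\end{proof}

\subsection{Global computation}
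Write $\Lie(A)=\fb\mathbf{v}$ with a fractional ideal $\fb$.
For each admissible $D$, including $D=1$, choose a nonzero $\alpha_D\in\Hom(J^D,A)$ and write $\Hom(J^D,A)=\fa_D^{-1}\alpha_D$.
Then $d\alpha_D=s_D\,\mathbf{v}$ for a differential $s_D$ on $X_0^D(M)$ with coefficients in $K$.
For each real embedding $\sigma$ of $K$, put $\|s_D^\sigma\|^2=\frac i2\int s_D^\sigma\wedge\overline{s_D^\sigma}$, and set
\[ \Pi_D=\Nm(\fa_D\fb)^{-2}\prod_\sigma\|s_D^\sigma\|^2 . \]

\begin{lem} \label{lem:periods}
We have $\Nm(\delta_1/\delta_D)=\Pi_1/\Pi_D$.
\end{lem}
\begin{proof}
We have $s_D^\sigma=\alpha_D^*\omega_\sigma$, where $\omega_\sigma$ is the differential on $A_\C$ given by $\omega_\sigma(t\mathbf{v})=\sigma(t)$.
As $\sigma$ is real, $\omega_\sigma\wedge\overline{\omega}_\sigma$ defines a $\sigma$-linear form on $\wedge^2_\cO H_1(A,\Z)$.
By Riemann's bilinear relations, its value at $\delta(\alpha_D)$ is $\int s_D^\sigma\wedge\overline{s_D^\sigma}$.
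Hence $\|s_1^\sigma\|^2/\|s_D^\sigma\|^2=\sigma(\delta(\alpha_1)/\delta(\alpha_D))$.
The element $\delta(\alpha_1)/\delta(\alpha_D)$ of $K$ generates $\fa_1^2\delta_1/(\fa_D^2\delta_D)$. Take the product over $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:norm}]
We have $s_1=m\,f\,dq/q$, where $m\in K$ generates $\fm\fa_1\fb$.
Every normalized newform of weight two and level $N$ has squared Petersson norm $O_\varepsilon(N^{1+\varepsilon})$, by the Rankin--Selberg method (see \cite{MM}). So
\begin{equation} \label{eqn:Pi1}
\Pi_1\le(\Nm\fm)^2(C_\varepsilon N^{1+\varepsilon})^d .
\end{equation}

Now let $D>1$ and $k=d\psi$. Define a nonzero section $s$ of $\cL^k$ on $\cX_\Q$ by
\[ s(P)=\Nm(\fa_D\fb)^{-\psi}\prod_\sigma\ \prod_{P'\mapsto P}s_D^\sigma(P') . \]
The form $s_D$ is a linear combination, with coefficients in $\fa_D\fb$, of differentials $\alpha^*\omega$ as in Lemma \ref{lem:denominators}.
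So $|s(P)|_p\le(\kappa_p/\rho_p)^k$ whenever $P$ reduces into a certain dense open subset of the fibre at $p$.
Put $Q=\prod_p\kappa_p/\rho_p$, so that $Q\ll_\varepsilon M^{1+\varepsilon}$.
Since $\cX$ is normal, $Q^{kl}s^l$ is an integral section for some $l\ge1$. Theorem \ref{thm:forms} gives
\[ \int|s|^{2/k}d\mu\gg_\varepsilon N^{-\varepsilon}D^{-3/2}M^{-2} . \]

In the other direction, apply the inequality of the means to the product over $P'$, and H\"older's inequality to the product over $\sigma$.
The hyperbolic area of $X_0^D(M)$ is $2\pi V\psi$, so we get
\[ \int|s|^{2/k}d\mu\le\frac{2}{\pi V\psi}\,\Pi_D^{1/d} . \]
Since $V\psi\gg_\varepsilon N^{1-\varepsilon}$, we conclude that $\Pi_D^{1/d}\gg_\varepsilon N^{1-2\varepsilon}D^{-3/2}M^{-2}$.
Combine this with \eqref{eqn:Pi1} and Lemma \ref{lem:periods}.
\end{proof}

\section{Proof of the main theorem} \label{sec:proof}
\subsection{A single newform}
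Assume (SS). From now on we take $A$ to be the variety with $H_1(A,\Z)=\cO\cdot H_1(A_f,\Z)$ inside $H_1(A_f,\Q)$.
Let $R=\Z[a_m:m\ge1]$ and $\iota=[\cO:R]$.

\begin{lem} \label{lem:manin}
We have $\iota\le(2N^3)^d$. The isogeny $A_f\to A$ has degree at most $\iota^2$, and $\Nm\fm\le2^d\iota$.
\end{lem}
\begin{proof}
By the Sturm bound, the $a_m$ with $m\le N^2$ span $K$ over $\Q$. In particular $d\le N^2$.
Their conjugates are at most $2N^2$ in absolute value, so Hadamard's inequality gives the first claim.

Fix a prime $\ell$, and let $W$ be a finite unramified extension of $\Z_\ell$ with large residue field.
Two general elements of $H_1(A_f,W)$ form a basis of $H_1(A,W)$ over $\cO\otimes W$.
Their span over $R\otimes W$ lies in $H_1(A_f,W)$ and has colength $2v_\ell(\iota)$ in $H_1(A,W)$. This bounds the degree.

The module $R\,\partial$ is a sublattice of $\Lie(A_f)$ whose index is the generalized Manin constant of $A_f$.
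For square-free $N$, this constant divides $2^d$ \cite[\S3]{ARS}.
For an isogeny of semistable abelian varieties over $\Q$, the index of the image on Lie algebras divides the degree \cite[\S2.1]{Ray}.
Therefore $\Nm\fm\le[\Lie(A):\cO\,\partial]\le2^d\iota^2/\iota$.
\end{proof}

\begin{prop} \label{prop:single}
We have $\prod_{p\mid N}\Nm(\fr\,\fc_p)\le N^{Cd}$.
\end{prop}
\begin{proof}
Lemma \ref{lem:reducible} and \eqref{eqn:gamma} bound $(\Nm\fr)^n$.
If $n\ge2$, then $\cP$ is the union of at most two nonempty subsets of even size.
Apply Proposition \ref{prop:monodromy}(1), Theorem \ref{thm:norm} and Lemma \ref{lem:manin} to each of them.

If $N=p$ is prime, then $\#\Phi_p(A_f)$ divides $\#\Phi_p(J_0(p))<p$ by Emerton's theorem \cite{Eme}.
The cokernel of $\Phi_p(A_f)\to\Phi_p(A)$ is a quotient of $\Xi_p(A)/\Xi_p(A_f)$, whose order divides the degree of the isogeny.
So $\Nm\fc_p\le p\,\iota^2$.
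\end{proof}

\subsection{The isogeny class}
Let $B$ be semistable and modular.
It is isogenous to a product $\prod_iA_i$, with repetitions allowed, where $A_i$ is attached to a newform $f_i$ of level $N_i$.
Since inertia acts unipotently, $f_i$ has trivial character and $N_i$ is square-free. Moreover $N_B=\prod_iN_i^{\dim A_i}$ \cite{Car}.
We choose each $A_i$ as in the previous subsection, and write $\cO_i$, $\fr_i$, $\fc_{p,i}$ for its ring and ideals.
The next lemma does not involve the degree of the isogeny.

\begin{lem} \label{lem:isogeny}
For every $p$, the order of $\Phi_p(B)$ divides $\prod_{i:\,p\mid N_i}\Nm(\fr_i\,\fc_{p,i})$.
\end{lem}
\begin{proof}
Fix a prime $\ell$ and a generator of $\Z_\ell(1)$. Let $\mathcal{N}$ be the composite
\[ T_\ell B\to Y_p(B)\otimes\Z_\ell\xrightarrow{\ v\ }\Xi_p(B)\otimes\Z_\ell\to T_\ell B . \]
It has rank $t=\sum_{i:\,p\mid N_i}\dim A_i$.
The $\ell$-part of $\#\Phi_p(B)$ is the greatest common divisor of its $t\times t$ minors.
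Let $W$ be a finite unramified extension of $\Z_\ell$.
For each $g$ in the group ring $W[\mathrm{Gal}(\overline{\Q}/\Q)]$, this $\ell$-part then divides the trace of $\wedge^t(g\mathcal{N})$.

That trace is an isogeny invariant, so we compute it on $\prod A_i$.
On $T_\ell A_i\otimes W$, the operator $g\mathcal{N}$ is linear over $\cO_i\otimes W$ and has rank at most one. It vanishes unless $p\mid N_i$.
Let $\theta_i(g)\in\cO_i\otimes W$ be its trace.
The trace of $\wedge^t(g\mathcal{N})$ is the product of the norms to $W$ of the $\theta_i(g)$ with $p\mid N_i$.

For such an $i$ and a prime $\lambda\mid\ell$ of $\cO_i$, choose a basis $\mathbf{e}_1,\mathbf{e}_2$ of $T_\lambda A_i$ with $\mathcal{N}\mathbf{e}_1=0$ and $\mathcal{N}\mathbf{e}_2=c\,\mathbf{e}_1$, where $c$ generates $\fc_{p,i}$ at $\lambda$.
Then $\theta_i(g)=c\,g_{21}$, where $g_{21}$ is the lower left entry of $g$.
As $g$ runs through the Galois group, the entries $g_{21}$ generate an ideal modulo which $\mathbf{e}_1$ spans a stable line. This ideal divides $\fr_i$.
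So the values of $\theta_i$ generate an ideal dividing $\fr_i\fc_{p,i}$.

The rings $\cO_i\otimes W$ have at most $\dim B$ maximal ideals in total.
If the residue field of $W$ is large, one element $g$ of the group ring attains the least valuation of $\theta_i(g)$ at all of them. This $g$ gives the lemma at $\ell$.
\end{proof}

Theorem \ref{thm:main}(1) follows by multiplying over $p$ and applying Proposition \ref{prop:single} to each $A_i$.

\subsection{Elliptic curves} \label{subsec:elliptic}
Let $A$ be any elliptic curve as in Assumption \ref{assu}, and put $T=\prod_{p\in\cP}v_p(\Delta)$.
We prove that $T$ satisfies the bounds \eqref{eqn:elliptic} in both cases (SS) and (FH).

The Manin constant of an optimal curve which is semistable away from $2$ is bounded \cite[Theorem 1.3]{Pas24}.
There is an isogeny $A_f\to A$ of degree at most $163$, so $\fm$ is bounded. Also $C^n\ll_\varepsilon N^\varepsilon$.

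If $n>0$ is even, apply Proposition \ref{prop:monodromy}(2) and Theorem \ref{thm:norm} with $D=\prod_{p\in\cP}p$. Then $M\le2^8$, and we obtain $T\ll_\varepsilon N^{3/2+\varepsilon}$.

If $n\ge3$ is odd, omit one prime $s\in\cP$ from $D$. Then $M\le2^8s$, and
\[ T/\fc_s\le C_\varepsilon N^\varepsilon\,(N/s)^{3/2+4/(n-1)}\,s^2 . \]
The product over $s$ gives $T^{n-1}\le(C_\varepsilon N^\varepsilon)^nN^{3(n-1)/2+6}$, which proves \eqref{eqn:elliptic}.

The exponent in \eqref{eqn:elliptic} is at most $3+\varepsilon$ when $n\ge4$.
For $n\le3$, the bound $\log|\Delta|\ll N\log N$ of \cite{MP} gives $T\ll_\varepsilon N^{3+\varepsilon}$.
This completes the proof of Theorem \ref{thm:main}. \qed

\section{Arithmetic applications} \label{sec:applications}
\subsection{The exponents in an $abc$ triple}
\begin{cor}
For coprime positive integers with $a+b=c$, the number of divisors of $abc$ is $O_\varepsilon(\rad(abc)^{3/2+\varepsilon})$.
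\end{cor}
\begin{proof}
Let $n$ be the number of odd primes dividing $abc$.
We use two consequences of the theory of $p$-adic linear forms in logarithms, both proved in \cite{Pas24}.
First, $v_2(abc)\ll_\varepsilon\rad(abc)^\varepsilon$.
Second, the number of divisors of $abc$ is $O_{\varepsilon,n}(\rad(abc)^{1+\varepsilon})$.

The second fact settles the case $n\le 3+6/\varepsilon$.
For larger $n$, \S\ref{subsec:elliptic} applied to the Frey--Hellegouarch curve gives $T\ll_\varepsilon\rad(abc)^{3/2+2\varepsilon}$.
The number of divisors of $abc$ is at most $(v_2(abc)+1)\,T$.
\end{proof}

\subsection{The essential minimum of the Faltings height}
The essential minimum of a height on $X$ is the infimum of the real numbers $x$ such that infinitely many algebraic points have height at most $x$.

\begin{cor}
On the Shimura curve of discriminant $D>1$, the essential minimum of the stable Faltings height is $\frac14\log D+O(\log\log D)$.
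\end{cor}
\begin{proof}
The metrized bundle $\cL$ is semipositive and ample on $X$.
By Balla\"y's theorem \cite{Bal}, the essential minimum of $h$ therefore equals the supremum of $-\frac1k\log\sup|s|$ over all $k\geq1$ and all nonzero $s\in H^0(\cX,\cL^k)$.
This supremum is at least $h_X-\frac14$ by \eqref{eqn:small}. It is at most $h_X+4\log\log D+C$ by Theorem \ref{thm:forms}.
Now use \eqref{eqn:KS} and \eqref{eqn:KRY}.
\end{proof}

\end{document}
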